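\documentclass[letterpaper,11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{op}[thm]{Question}
\newtheorem{asm}{Assumption}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}

\title{Strict Convexity Properties of the Quenched Rate Function for a Planar Random Walk in Random Environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a random walk in a uniformly elliptic i.i.d.\ environment on $\Z^2$, we prove that the quenched large deviation rate function is strictly convex in every non-radial direction, outside the region where it is affine along the segment to the origin. No assumption of ballisticity, small disorder or smoothness is made. The proof shows that a flat piece would allow favorable paths to be spliced together at an arbitrarily small cost in entropy.
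\end{abstract}

\section{Introduction and Statement of Main Results}

The subject of this paper is the shape of the quenched rate function of a nearest neighbor random walk in random environment (RWRE) in the plane. Let $\mathcal E=\{\pm e_1,\pm e_2\}$. An \emph{environment} $\omega$ assigns a probability vector $\omega(x,\cdot)$ on $\mathcal E$ to each $x\in\Z^2$. Under the \emph{quenched} law $P_\omega$, the walk $X_n$ starts at $0$ and steps from $x$ to $x+e$ with probability $\omega(x,e)$. We write $P$ for the law of the environment, $E$ for expectation, and $|\cdot|$ for the $\ell^1$ norm. Two assumptions are in force throughout.

\begin{asm}[Uniform ellipticity]\label{aUE}
The entries $\omega(x,e)$ are a.s.\ bounded below by a positive constant.
\end{asm}
\begin{asm}[Independence]\label{aIID}
The vectors $\omega(x,\cdot)$, $x\in\Z^2$, are i.i.d.
\end{asm}

The quenched large deviation principle is due to Zerner \cite{Ze} for nestling walks and to Varadhan in general.

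\begin{thm}[Varadhan \cite{Va}]\label{tV}
For $P$-a.e.\ $\omega$, the laws of $X_n/n$ under $P_\omega$ satisfy a large deviation principle with a deterministic convex rate function $I$, which is finite on $\{|v|\le1\}$. Its Legendre transform is $\Lambda(\eta)=\lim_n n^{-1}\log E_\omega e^{\eta\cdot X_n}$, and
\begin{equation}\label{lstar}
\lambda_*:=\min\Lambda=-I(0)=\inf_{\eta\in\R^2}\ \operatorname*{ess\,sup}_\omega\ \log\sum_{e\in\mathcal E}\omega(0,e)e^{\eta\cdot e}.
\end{equation}
\end{thm}

See also \cite{DRSZ} for formula \eqref{lstar}. On $\Z$ the shape of the rate functions is well understood \cite{CGZ}. In higher dimensions, Peterson and Zeitouni \cite{PZ} and Yilmaz \cite{Y1} used regeneration times to show that the \emph{annealed} rate function of a ballistic walk is strictly convex on an open set next to the limiting velocity. In the nestling case, \cite{PZ} also found an open set on which it is linear along rays from the origin. For $d\ge4$ the quenched and annealed functions agree near the velocity \cite{Y2}, so strict convexity passes to $I$ there. In the plane they can differ in every neighborhood of the velocity \cite{YZ}, and $I$ has to be studied directly. Recent work on the rate functions near the origin can be found in \cite{DRSZ,LG}.

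Strict convexity of $I$ is a problem of the same kind as strict convexity of the limit shape in first-passage percolation. That problem was recently settled in the plane for exponential weights \cite{OAI}, and differentiability of the shape function of the planar corner growth model is treated in \cite{JRS}. We do not use these results. In an RWRE the weights depend on the direction of the step, are tied together at each site, and may take only finitely many values.

Let
\[
\mathcal A:=\{v:\ |v|<1\text{ and $I$ is not affine on the segment }[0,v]\}.
\]
Our main results are as follows.

\begin{thm}\label{tMain}
Let Assumptions \ref{aUE} and \ref{aIID} hold.
\begin{enumerate}
\item For every $\lambda>\lambda_*$, the level set $\{\Lambda=\lambda\}$ is a $C^1$ curve.
\item If $I$ is affine on a segment which lies in $\{|v|<1\}$ and meets $\mathcal A$, then this segment lies on a ray from the origin.
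\end{enumerate}
\end{thm}

\begin{thm}\label{tPath}
Let Assumptions \ref{aUE} and \ref{aIID} hold, and let $v\in\mathcal A$. For every $\e>0$ there is a $\delta>0$ such that, for $P$-a.e.\ $\omega$,
\[
\limsup_{n\to\infty}\frac1n\log P_\omega\Big(\max_{k\le n}\operatorname{dist}(X_k,[0,nv])>\e n\ \Big|\ |X_n-nv|<\delta n\Big)<0 .
\]
\end{thm}

\noindent\textbf{Remarks:} \textbf{1.} Both theorems follow from Theorem \ref{tAlpha}, which says that the Lyapunov exponent of a uniformly killed planar RWRE has a strictly convex unit ball.\\
\textbf{2.} Theorem \ref{tMain} falls short of full strict convexity on $\mathcal A$, since radial affine pieces are not excluded. See Section \ref{sOpen}.

\medskip
Our approach is the following. Suppose that the unit ball has a flat piece. After a suitable tilt, travel in the directions of that piece is free to leading order. Let $U(\ell)$ be the typical size of the largest log-weight between two points of a box of size $\ell$. Changing the law of the environment at an entropy cost $y$ cannot produce a log-weight much larger than $U(e^y\ell)$. On the other hand, paths in the two extreme directions of the flat piece are nearly straight, and in the plane they must cross. By switching between them on a geometric sequence of scales we build connections which are almost free, both in weight and in entropy. With these we string together the best paths of many boxes, and the upper bound is violated.

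The crossing argument goes back to Alm \cite{Al}, and we use the form given to it by Fomin \cite{Fo}. The fractional moment estimates are of the type used in \cite{YZ}.

Section \ref{sKill} introduces killed walks and the function $U$. The upper bound is proved in Section \ref{sUpper}, and the connections are constructed in Section \ref{sLegs}. Section \ref{sLower} derives the contradiction and completes the proofs. Notation and facts concerning entropy are collected in the Appendix.

\section{Killed Walks and the Function $U$}\label{sKill}

Let $w(x,\cdot)$, $x\in\Z^2$, be i.i.d.\ vectors indexed by $\mathcal E$, which we call \emph{rows}. Assume that for some $\kappa>0$,
\[
w(x,e)\ge\kappa\qquad\text{and}\qquad\sum_e w(x,e)\le e^{-\kappa}.
\]
We again write $P$ for their law. The weight $w(\gamma)$ of a finite path is the product of $w$ over its steps, and $G(x,x')$ is the total weight of the paths from $x$ to $x'$. The letters $c,C$ denote positive constants which may change from line to line. They never depend on the scales and parameters chosen later. The paths of length $n$ from a given site have total weight at most $e^{-\kappa n}$. Hence
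\begin{equation}\label{Gb}
\kappa^{|x-x'|}\le G(x,x')\le Ce^{-\kappa|x-x'|},\qquad G(x,z)G(z,x')\le C\,G(x,x').
\end{equation}
The last bound is obtained by cutting at the first visit to $z$, and it also holds for paths restricted to a subset of $\Z^2$. By subadditivity there is a convex, positively homogeneous function $\alpha$ on $\R^2$, the \emph{Lyapunov exponent}, such that $\alpha(x)\ge\kappa|x|$ and
\begin{equation}\label{alpha}
E\log G(0,x)\le C-\alpha(x),\qquad E\log G(0,x)=-\alpha(x)+o(|x|).
\end{equation}

\begin{thm}\label{tAlpha}
If $x,x'\ne0$ do not lie on a common ray from the origin, then $\alpha(x+x')<\alpha(x)+\alpha(x')$.
\end{thm}

We first record a concentration estimate.

\begin{lem}\label{lConc}
For all real $s$, $E\exp\{s(\log G(0,x)-E\log G(0,x))\}\le Ce^{Cs^2(1+|x|)}$.
\end{lem}
\begin{proof}
Choose a path from $0$ to $x$ with probability proportional to its weight. Its mean number of visits to $z$ is $n_w(z)=G(0,z)G(z,x)/G(0,x)\le C$, and its mean length is at most $C(1+|x|)$. Thus $\sum_z n_w(z)^2\le C(1+|x|)$. If $G'$ corresponds to rows $w'$, Jensen's inequality gives
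\[
\log G(0,x)-\log G'(0,x)\le\log(1/\kappa)\sum_{z:\,w(z,\cdot)\ne w'(z,\cdot)}n_w(z).
\]
By Talagrand's convex distance inequality \cite{Ta}, $\log G(0,x)$ deviates from its median by more than $b$ with probability at most $4e^{-cb^2/(1+|x|)}$.
\end{proof}

\emph{Until the end of Subsection \ref{ssIns} we assume that Theorem \ref{tAlpha} is false.} Then there is a linear function $h\le\alpha$, the \emph{height}, such that $\{\alpha=h=1\}$ is a segment $[v_-,v_+]$ with $v_-\ne v_+$. Let $u$ be the linear function with $u(v_\pm)=\pm1$, and put $c_0=\max_e(|h(e)|+|u(e)|)$. From now on, the weight of a path $\gamma$ from $x$ to $x'$ means the tilted weight
\[
W(\gamma)=w(\gamma)e^{h(x')-h(x)},
\]
and $W(\Gamma)$ is the total weight of a set $\Gamma$ of paths. We will often use that
\begin{equation}\label{len}
W\big(\text{paths of length $n$ from $x$ which gain height at most $b$}\big)\le e^{b-\kappa n}.
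\end{equation}
Let $g_D(x,x')$ be the total weight of the paths from $x$ to $x'$ whose sites, except possibly the last, lie in $D$. It depends only on the rows in $D$. Put $g=g_{\Z^2}$ and $B_\ell=[-\ell,\ell]^2\cap\Z^2$. For finite $D$ and for $\ell\ge1$, define
\[
M(D)=\max_{x,x'}\log g_D(x,x')\ge0,\qquad M_\ell=M(B_\ell),\qquad U(\ell)=EM_\ell+\log(2\ell).
\]
The function $U$ is increasing and right continuous. From \eqref{len}, \eqref{alpha} and Lemma \ref{lConc},
\begin{equation}\label{Ub}
g(x,x')\le2e^{M(x+B_{Cb})}\ \text{ if }b\ge1\vee h(x'-x),\qquad M_\ell\le C\ell,\qquad U(\ell)\le C\sqrt\ell\,\log(2\ell).
\end{equation}

Planarity will enter through the next lemma.

\begin{lem}\label{lCross}
Suppose that every path counted in $g_D(z,x)$ shares a site with every path counted in $g_{D'}(z',x')$. Then
\[
g_D(z,x)\,g_{D'}(z',x')\le g_{D\cup D'}(z,x')\,g_{D\cup D'}(z',x).
\]
\end{lem}
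\begin{proof}
Consider pairs of paths in $D\cup D'$, started at $z$ and $z'$, such that the second meets the loop erasure of the first. By Fomin's identity \cite[Theorem 6.1]{Fo}, such pairs have the same total weight whether their endpoints are $(x,x')$ or $(x',x)$. The loop erasure of a path counted in $g_D(z,x)$ is again such a path. So every pair counted on the left side is of this kind.
\end{proof}

\section{Upper Bound}\label{sUpper}

We begin with an inequality in the spirit of van den Berg and Kesten \cite{BK}.

\begin{lem}\label{lTail}
There is a constant $C_1\ge1$ such that for $\ell\ge1$, $y\ge2$ and all integers $k\ge1$,
\[
P\big(M_\ell>kC_1U(e^y\ell)\big)\le e^{-ky}.
\]
In particular $Ee^{sM_\ell}\le e^y$ for $s=y/(2C_1U(e^y\ell))$.
\end{lem}
\begin{proof}
Let $b=2EM_{e^y\ell}$. The box $B_{e^y\ell}$ contains at least $e^y$ disjoint translates of $B_\ell$, and $P(M_{e^y\ell}\le b)\ge1/2$. Therefore $P(M_\ell>b)\le e^{-y}$.

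List the sites of $B_\ell$ by increasing height, and let $D$ be a final segment of the list. If $M(D)>b$, write $D=D^-\cup\{z\}\cup D^+$ in this order, where $D^-$ is the longest initial segment of $D$ with $M(D^-)\le b$. Cut a path in $D$ when it first leaves $D^-$, and again after its last subsequent step from $D^-\cup\{z\}$, if there is one. The middle piece gains height at most $c_0$, so its weight sums to at most $C$. Summing over the two cut points,
\[
M(D)\le b+M(D^+)+C\log(2\ell).
\]
Start from $D=B_\ell$ and repeat with $D^+$ in place of $D$. The rows in $D^+$ are independent of the construction so far. So the probability that $k$ rounds take place is at most $e^{-ky}$, and otherwise $M_\ell\le k(b+C\log(2\ell))$.
\end{proof}

We will twice decompose paths according to levels. Let $r>c_0+1$, $C_0=4/\kappa$, and $S_k=\{kr\le h<(k+1)r\}$. Let $T_k$ be the first time at which a path has height at least $kr$. Suppose that $kr\le h(z)<kr+c_0$ and $h(z')\ge kr$, and consider the paths from $z$ to $z'$ which stay below height $(k+1)r$ before their last step. By \eqref{len}, those of a given length $n>C_0r$ have total weight at most $e^{-\kappa n/2}$. We cut the others just after their last visit to $\{h<kr\}$, which bounds their total weight by
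\begin{equation}\label{piece}
C\sum_{z''}e^{-\kappa|z-z''|}\,g_{S_k\cap(z+B_{C_0r})}(z'',z').
\end{equation}
Here $z''$ ranges over the sites of $z+B_{C_0r}$ with $kr\le h(z'')<kr+c_0$. This bound depends only on the rows in $S_k$.

\begin{prop}[Upper bound]\label{pUp}
Let $L>c_0+1$ and $y\ge2$. For any joint law of the rows $w$ and a random site $X$,
\[
E\log g(0,X)\le C\,U(Ce^yL)\Big(1+\frac{E\,h(X)^+}{L}+\frac{\cH(w)}{y}\Big).
\]
\end{prop}
\begin{proof}
Write $U'=U(Ce^yL)$. If $U'\ge L$, the claim follows from $\log g(0,X)\le C+h(X)$. Otherwise take $r=L$ and $s=y/(2C_1U')$, so that $c/L\le s\le1$.

Let $Z_n$ be the maximum of $g(0,x)$ over $nL\le h(x)<(n+1)L$. Cut a path to such an $x$ at $T_1,\dots,T_n$ and when it first reaches height $h(x)$. What follows the last cut contributes a factor at most $C$. Give a site the index $j=\lfloor u/L\rfloor$. Consider the $k$th piece, started from a site of index $j$ and summed over all endpoints of index $j'$. By \eqref{piece} its weight is at most $CL^2e^{M_{k,j}}$, where $M_{k,j}$ is $M$ of the part of $S_k$ in a box of radius $CL$. If $|j-j'|>C$, its weight is at most $Ce^{-cL|j-j'|}$.

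Now use $(\sum a_i)^s\le\sum a_i^s$, the independence of the slabs $S_k$, and Lemma \ref{lTail}. Under $P$ this gives $EZ_n^s\le e^{Cy(n+1)}$. Hence $\sum_{n\ge0}Z_n^se^{-(Cy+1)(n+1)}$ has mean at most one under $P$. The claim follows from \eqref{DV}, since $g(0,x)\le C$ when $h(x)<0$.
\end{proof}

\section{Connections Along the Extreme Directions}\label{sLegs}

\subsection{Straight paths}

Fix a sign $\s\in\{+,-\}$. For a path from $0$ stopped at $T_n$, let $z_k$ be its position at time $T_k$, and put
\[
u_k=\frac{u(z_{k+1}-z_k)}r,\qquad \beta_k=|u_k-\s|+\Big(\frac{T_{k+1}-T_k}r-C_0\Big)^+ .
\]
Let $\Gamma_n$ be the set of such paths for which $\sum_{k<n}\beta_k\le\delta n$. The next lemma uses that $v_\s$ is an endpoint of the flat piece.

\begin{lem}\label{lStraight}
For every $\delta>0$ and every large enough $r$, $\ E\log W(\Gamma_n)\ge-o(n)$ as $n\to\infty$.
\end{lem}
\begin{proof}
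Define $\beta_k'$ like $\beta_k$, with $(\s u_k-1-\delta/8)^+$ in place of $|u_k-\s|$. We have $|u|\le h$ wherever $\alpha=h$. By compactness,
\[
\big(\s u-(1+\delta/8)h\big)^+\le C_\delta(\alpha-h)\quad\text{on }\R^2.
\]
Multiply the weight of the piece from $z=z_k$ to $z'=z_{k+1}$ by $e^{\theta r\beta_k'}$, where $\theta=\theta(\delta)>0$ is small. By \eqref{piece} and the sentences before it, the total over such pieces is at most
\[
Y_k(z,z')=C\,\mathbf 1_{\{z'\in z+B_{C_0r}\}}\sum_{z''}g_{S_k}(z'',z')\,e^{(\alpha-h)(z'-z'')}+Ce^{-\kappa|z-z'|/4}.
\]
With $s=r^{-1/2}$, \eqref{alpha} and Lemma \ref{lConc} give $\sum_{z'}EY_k(z,z')^s\le r^C$. The slabs are independent. So the $s$th power of the total weight of the paths with $\sum_k\beta_k'>\delta n/8$ has mean at most $r^{Cn}e^{-\theta\sqrt r\,\delta n/8}$. For large $r$ this is at most $e^{-n}$.

Let $x_n$ be a site within distance $C$ of $nrv_\s$ such that $h(x_n)\ge nr$. Cutting at $T_n$ gives
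\[
g(0,x_n)\le C\sum_\gamma W(\gamma)e^{-\kappa|z_n-x_n|},
\]
where the sum is over paths stopped at $T_n$. In probability, $g(0,x_n)=e^{o(n)}$ by \eqref{alpha} and Lemma \ref{lConc}, and $\sum_\gamma W(\gamma)\le e^{o(n)}$ by \eqref{len} and \eqref{Ub}. Hence, with probability tending to one, the paths with
\[
\sum_k\beta_k'\le\delta n/8\qquad\text{and}\qquad\Big|\sum_k(\s u_k-1)\Big|\le\delta n/8
\]
have total weight at least $e^{-o(n)}$. They belong to $\Gamma_n$, because $|a|=2a^+-a$. Finally, once $\Gamma_n$ is non-empty, $W(\Gamma_n)\ge e^{-Cnr}$ in every environment.
\end{proof}

\subsection{Legs}

Fix $A\ge100$. For $R$ large compared with $A$, define the \emph{node} and the two \emph{ports} of scale $R$ by
\[
N_R=\{-R\le h<R,\ |u|\le2R\},\qquad \Pi_R^\s=\{3R\le h<6R,\ |u-\s h|\le R/A\}.
\]
Their translates by lattice vectors are given the same names. Each has a bottom level and a top level.An \emph{entrance} of such a set is one of its sites having a neighbor below the bottom level. An \emph{exit} is a site at or above the top level having a neighbor in the set. Let $\In_R^\s$ be the entrances of $N_R$ with $|u+\s R|\le R/2$, and let $\Out_R^\s$ be the exits with $|u-\s R|\le R/2$. A path which follows the line $\R v_\s$ thus goes from $\In_R^\s$ to $\Out_R^\s$. Fix an exit $o_R$ with $|u|\le R/4$.

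A \emph{$\s$-profile} is a function on the exits of $N_R$ which is a non-negative linear combination of the functions $g_{N_R}(z,\cdot)$, $z\in\In_R^\s$. Put
\[
\rho_R^\s(x)=\min_{z\in\In_R^{-\s}}\frac{g_{N_R}(z,x)}{g_{N_R}(z,o_R)},\qquad x\in\Out_R^\s.
\]
Inside $N_R$, every path from $\In_R^\s$ to $\Out_R^\s$ meets every path from $\In_R^{-\s}$ to $o_R$. So Lemma \ref{lCross} gives, for $x\in\Out_R^\s$,
\begin{equation}\label{turn}
f(x)\le\rho_R^\s(x)f(o_R)\ \text{ for $\s$-profiles }f,\qquad
f(x)\ge\rho_R^\s(x)f(o_R)\ \text{ for $(-\s)$-profiles }f.
\end{equation}

A \emph{leg} of sign $\s$ from scale $R_1$ to scale $R_2$ consists of a \emph{displacement} $p\in\Z^2$ with $h(p)\ge6R_1+R_2$, together with rows on the region
\[
N_{R_1}\cup\{R_1\le h<h(p)-R_2\}\cup(p+N_{R_2}).
\]
A path from $\Out_{R_1}^\s$ to an exit of $p+N_{R_2}$ is \emph{admissible} if
\begin{itemize}
\item all of its sites but the last lie in this region;
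\item it meets $\{3R_1\le h<6R_1\}$ only in the port $\Pi_{R_1}^\s$;
\item its last stay in $p+N_{R_2}$ begins in $p+\In_{R_2}^\s$.
\end{itemize}
Let $\mathcal K(x,x')$ be the total weight of the admissible paths from $x$ to $x'$. The \emph{value} of the leg is
\[
\Xi=\log\sum_{x\in\Out_{R_1}^\s}\rho_{R_1}^\s(x)\,\mathcal K(x,p+o_{R_2}).
\]
Note that $|\Xi|\le C|p|$. For any $f\ge0$, the function $f\mathcal K$ is a $\s$-profile at the second node. By \eqref{turn},
\begin{equation}\label{value}
(f\mathcal K)(p+o_{R_2})\ \begin{cases}\le e^{\Xi}f(o_{R_1})&\text{if $f$ is a $\s$-profile,}\\ \ge e^{\Xi}f(o_{R_1})&\text{if $f$ is a $(-\s)$-profile.}\end{cases}
\end{equation}
Thus the same number is an upper bound for a path that keeps its direction, and a lower bound for a path that has just turned.

The values may fluctuate greatly, and we control only their means. To use these means, the two legs that share a node must give it \emph{exactly} the same law. This is the purpose of (i) below.

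\begin{prop}\label{pLeg}
Given $A$ and $\e>0$, there are $\e'>0$ and $R_0$ with the following property. Let $R\ge R_0$ and $R'\in\{R,2R\}$. Let $a\in\Z^2$ lie within distance $2$ of the line $\R v_\s$, with $20R\le h(a)\le100R$. Then there are sets of row configurations on $N_R$ and on $N_{R'}$, called \emph{good}, each of probability at least $1-\e'/10$, for which the following holds.

Let $\cG,\cG'$ be any subsets of the two good sets, each of probability at least $1-\e'$. Then there are laws $Q^\uparrow$ and $Q^\downarrow$ on legs of sign $\s$, from scale $R$ to $R'$ and from scale $R'$ to $R$ respectively, such that:
\begin{itemize}
\item[(i)] under each law, the rows on the node of scale $R$ have law $P(\cdot\,|\,\cG)$, and those on the node of scale $R'$ have law $P(\cdot\,|\,\cG')$;
\item[(ii)] under each law, $h(p)\ge h(a)-C$, and the four quantities $\cH(w\,|\,p)$, $H(p)$, $\Pr(p\ne a)$ and $E|p-a|/R$ are at most $\e$;
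\item[(iii)] $E_{Q^\uparrow}\Xi+E_{Q^\downarrow}\Xi\ge-\e$.
\end{itemize}
\end{prop}
\begin{proof}
We choose $\e'$ small, then $\delta$ small, then $R_0$ large, and finally $n$ large. Below, $\delta'$ stands for quantities that can be made arbitrarily small by the last three choices. Put $r=R/(CA)$ with $C$ large. Sample $w$ from $P$, and then $\gamma\in\Gamma_n$ with probability proportional to $W(\gamma)$. The legs will be cut out along $\gamma$.

\emph{Step 1: placing nodes.} Consider the integers $j$ with $200R\le2jh(a)\le nr-200R$, and let $n'\asymp n/A$ be their number. Let
\[
d_j=(u-\s h)(z_k-2ja),\qquad k=\lfloor2jh(a)/r\rfloor.
\]
Then $\sum_j|d_j-d_{j-1}|\le r\delta n+Cn'$. Put $m_j=m_{j-1}$ if $|d_j-rm_{j-1}|\le2r$. Otherwise, and for the first $j$, put $m_j=\lfloor d_j/r\rfloor$. Between two changes of $m_j$ the sequence $d_j$ moves by at least $r$, so $\sum_j|m_j-m_{j-1}|\le\delta'n'$. Let $[m]$ be a site nearest to the point where $h=0$ and $u=mr$, and put $x_j=2ja+[m_j]$. The two nodes of index $j$ are $x_j+N_R$ and $x_j+a+N_{R'}$.

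Call $j$ \emph{straight} if, at heights within $120R$ of $h(x_j)$, the path satisfies $|(u-\s h)(\cdot-x_j)|\le R/(2A)$ and is never more than $R/2$ below its running maximal height. This can fail only in two ways:
\begin{itemize}
\item the sum of $\beta_k$ over $|kr-2jh(a)|\le200R$ exceeds $1$;
\item a later piece descends to that range of heights.
\end{itemize}
The $k$th piece can cause the second failure for at most $C\beta_k$ indices. Hence at most $\delta'n'$ indices are not straight.

Let $\mathcal D$ record the sequence $(m_j)$ and the set of straight indices. By the two bounds just proved, $\mathcal D$ takes at most $e^{\delta'n'}$ values. So $\cH(w\,|\,\mathcal D)\le H(\mathcal D)\le\delta'n'$.

\emph{Step 2: marking.} Choose $j$ uniformly. Let $\nu$ be the law of the rows on its two nodes, restricted to the event that $j$ is straight. The nodes are disjoint. By superadditivity of $\cH$ and Pinsker's inequality, $\nu$ is within $\delta'$ of the product law in total variation.

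Take the good sets from Lemma \ref{lMarg}. Given $\cG$ and $\cG'$, that lemma provides $\nu'\le\nu$ with marginals $\varrho P(\cdot\,|\,\cG)$ and $\varrho P(\cdot\,|\,\cG')$, where $\varrho=1-4\e'$. Mark each straight $j$ with probability $d\nu'/d\nu$, evaluated at its two nodes. The mean number of marks is $\varrho n'$. So the set of marks has entropy at most $C\sqrt{\e'}\,n'$.

Each marked $j$ yields an up leg, from its first node to its second. It also yields a down leg, from its second node to the first node of the next marked index $j^+$. For the last marked index we form an artificial down leg instead. It has displacement $a$, its final node carries the rows of the first node of the first marked index, and its remaining rows outside the two nodes are fresh.

Let $Q^\uparrow$ and $Q^\downarrow$ be the mean counting measures of the up legs and of the down legs, divided by $\varrho n'$. Every marked node is used exactly once by each family, so (i) holds.

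Within one family the legs use disjoint sets of rows. By superadditivity, $\cH(w\,|\,p)\le(\delta'+C\sqrt{\e'})/\varrho$. For up legs and for the artificial leg, $p=a$. For the other down legs,
\[
p-a=2(j^+-j-1)a+[m_{j^+}]-[m_j].
\]
The integers $j^+-j-1$ and $|m_{j^+}-m_j|$ have means at most $4\e'/\varrho$ and $\delta'/\varrho$. If both vanish, then $p=a$. Otherwise they determine $p$ up to boundedly many possibilities. This proves (ii).

\emph{Step 3: the mean value.} Let $\Gamma(\mathcal D)$ be the set of paths in $\Gamma_n$ with the same data as $\gamma$. Then
\[
E\log W(\Gamma(\mathcal D))=E\log W(\Gamma_n)-H(\mathcal D\,|\,w)\ge-o(n)-\delta'n'.
\]
Cut a path of $\Gamma(\mathcal D)$ when it first reaches the top level of each marked node. By straightness, the pieces between cuts are admissible, and the initial pieces are dominated by a $\s$-profile. The initial and final pieces contribute a factor of at most $n^Ce^{CR+2M_{Cnr}}$, whose logarithm has mean $o(n)$. So the first line of \eqref{value} gives
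\[
E\log W(\Gamma(\mathcal D))\le\varrho n'\big(E_{Q^\uparrow}\Xi+E_{Q^\downarrow}\Xi\big)+o(n).
\]
The artificial leg affects only the error term. This proves (iii).
\end{proof}

\subsection{Chains}

Fix $R\ge R_0$ and $R^*=2^jR$, and put $n_0=2j+8$. A \emph{unit} is the following sequence of $n_0$ legs, with alternating signs starting from $+$:
\begin{itemize}
\item five legs from scale $R$ to scale $R$;
\item $j$ legs, each of which doubles the scale;
\item three legs from scale $R^*$ to scale $R^*$;
\item $j$ legs, each of which halves the scale.
\end{itemize}
Each leg is given a \emph{nominal} displacement $a$ as in Proposition \ref{pLeg}, of height about $40$ times its smaller scale. The two legs between a given pair of consecutive scales have the same sign, and we give them the same $a$. Since $v_+$ and $v_-$ span $\R^2$, we can add any prescribed $\zeta\in B_{cR^*}$ to the total nominal displacement by adjusting the first two legs of scale $R^*$.

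At each scale, take for $\cG$ the intersection of the good sets involved at that scale. There are fewer than ten of these. The doubling and halving legs receive the laws $Q^\uparrow$ and $Q^\downarrow$. A leg between equal scales receives whichever of the two laws has the larger mean value. Only the five legs that touch scale $R^*$ have laws depending on $\zeta$.

Given $\zeta_1,\dots,\zeta_m$, form a \emph{chain} of $m$ units. Each leg is sampled conditionally on the rows of its first node, which is identified with the last node of the preceding leg. All remaining sites get fresh rows. By (i), every leg has exactly its assigned law.

Let $X_i$ be the center of the last node of unit $i$, and let $X_0=0$. Let $\Delta_i$ be the difference between $X_i-X_{i-1}$ and its nominal value, and let $\mathbf p$ be the list of all displacements. Let $Z$ be the total weight of the paths which cross the first node from a fixed site of $\In_R^-$, and then follow admissible paths through all the legs to $X_m+o_R$.

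\begin{lem}\label{lChain}
Let $\zeta=(\zeta_i)$ be random, each $\zeta_i$ taking at most $N$ values.
\begin{itemize}
\item[(a)] $E\log Z\ge-\e n_0m-CR$ and $E\log g(X_{i-1},X_i)\ge-\e n_0-CR$.
\item[(b)] $\cH(w\,|\,\zeta,\mathbf p)\le\e n_0m$. For the rows and displacements of $k$ consecutive legs, the corresponding bound is $\e k$.
\item[(c)] $h(X_i-X_{i-1})\ge R^*$, $\ E|X_i-X_{i-1}|\le CR^*$, and $H(\Delta_i)\le\e n_0+C\sqrt\e\log(2N)$.
\end{itemize}
\end{lem}
\begin{proof}
The signs alternate, so (a) follows from the second line of \eqref{value} and from (iii).

For (b), fix $\zeta$. Compare with the law under which the displacements are independent, with their given marginals, and the rows are independent of them with law $P$. The density of the chain is the product of the densities of its legs, times a factor $P(\cG)\le1$ for each shared node. Take logarithms and use (ii).

Part (c) also follows from (ii). For the five legs that depend on $\zeta_i$, the error $p-a$ is encoded by saying whether it vanishes, and by revealing $\zeta_i$ if it does not.
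\end{proof}

\section{Lower Bounds}\label{sLower}

\subsection{Growth of $U$}

We first show that the mere number of available chains makes $U$ large.

\begin{prop}\label{pLog}
$U(\ell)/\log\ell\to\infty$ as $\ell\to\infty$.
\end{prop}
\begin{proof}
Fix a small $\e$. Take $A=100$, $R=R_0$ and $R^*\in[\ell,2\ell)$, so that $n_0\le C\log\ell$. Let the $\zeta_i$ be independent and uniform on $B_{cR^*}$, and put $\mathbf X=(X_1,\dots,X_m)$. By Lemma \ref{lChain} and \eqref{MI},
\[
H(\mathbf X\,|\,w,X_m)\ge H(\zeta)-\sum_iH(\Delta_i)-\e n_0m-H(X_m)\ge m\big[(2-C\sqrt\e)\log\ell-C\big]-C\log(m\ell).
\]
Let $\Sigma$ be the sum of $\prod_{i\le m}g(x_{i-1},x_i)$ over all $x_1,\dots,x_{m-1}$, where $x_0=0$ and $x_m=X_m$. By Jensen's inequality,
\[
E\log\Sigma\ge\sum_iE\log g(X_{i-1},X_i)+H(\mathbf X\,|\,w,X_m).
\]
A path of length $n$ is counted in $\Sigma$ at most $\binom{n+m}m\le C^me^{\kappa n/2}$ times. So \eqref{Gb} and \eqref{len} give $\Sigma\le2\binom{n_1+m}mg(0,X_m)$, where $n_1=\lceil C(|X_m|+m)\rceil$. By Jensen's inequality, the logarithm of this binomial coefficient has mean at most $m\log(C\ell)$.

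Altogether, $E\log g(0,X_m)\ge\frac12m\log\ell$ when $\ell$ is large and $m$ is large enough. Apply Proposition \ref{pUp} with $L=\ell^2$ and $y=\log\ell$, and let $m\to\infty$. We get
\[
\tfrac12\log\ell\le C\,U(C\ell^3)\,(\ell^{-1}+\e)
\]
for all large $\ell$. Since $\e$ is arbitrary, the proof is complete.
\end{proof}

Next we select scales at which $U$ is regular.

\begin{lem}\label{lScale}
There are pairs $(\ell,y)$, with $y\ge2$ and $U(\ell)/y$ arbitrarily large, such that
\[
U(\xi\ell)\le\xi^{1/y}U(\ell)\quad\text{for }1/\ell\le\xi\le1,\qquad U(\xi e^y\ell)\le C\xi^{3/5}U(\ell)\quad\text{for }\xi\ge1.
\]
\end{lem}
\begin{proof}
By \eqref{Ub}, $\chi:=\limsup\log U(\ell)/\log\ell\le1/2$.

If $\chi=0$, take $y$ large and let $\ell$ maximize $U(\ell)\ell^{-1/y}$ on $[1,\infty)$. Both inequalities hold. Moreover $U(\ell)/y\ge U(e^y)/(ey)$, which tends to infinity by Proposition \ref{pLog}.

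If $\chi>0$, take $y=2/\chi$. Choose a large $\ell_1$ at which $U(\ell)\ell^{-1/y}$ equals its running maximum. Then let $\ell$ maximize $U(\ell)\ell^{-3/5}$ on $[\ell_1,\infty)$.
\end{proof}

\subsection{Preparing the best path of a box}

From now on the parameters are chosen in the following order:
\begin{enumerate}
\item a large integer $K$;
\item a large $t$;
\item a large $A$;
\item a small $\e$;
\item a pair $(\ell,y)$ from Lemma \ref{lScale} with $U(\ell)/y$ large.
\end{enumerate}
Put
\[
U=U(\ell),\qquad J=\lceil ty\rceil,\qquad R=\max(R_0,\ell e^{-ty}),\qquad V=J+\min\{JR,\ t\,U(e^yJ^2R)\}.
\]
The quantity $V$ will bound all losses. If $R=R_0$, then $V\le CtyR_0$. Otherwise Lemma \ref{lScale} gives $V\le J+Ct^2e^{-t}U$. In both cases,
\begin{equation}\label{V}
V/U\text{ is as small as we wish.}
\end{equation}
Note also that $\log R\le V$, and that $JR/\ell$ is small.

Let $\mathcal B\subset B_{CK\ell}$ be a union of $K^2$ disjoint translates of $B_{2\ell}$, called \emph{cells}. A \emph{frame} is a pair $\phi=(\Pi,\Pi')$ of ports of scale $R$, of any signs, which lie in one cell, with $\Pi'$ above the top level of $\Pi$. Let $S_\phi$ be the part of that cell between the bottom level of $\Pi$ and the top level of $\Pi'$. The frame is \emph{rich} if
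\begin{equation}\label{rich}
g_{S_\phi}(z,x')\ge e^{U/2}\,g_\Pi(z,x)\,g_{\Pi'}(z',x')
\end{equation}
for all entrances $z,z'$ and exits $x,x'$ of $\Pi,\Pi'$ respectively. Richness depends only on the rows in $S_\phi$.

\begin{lem}\label{lFrame}
Jointly with rows $w$ of law $P$, one can define a random $\Phi$, which is either a rich frame or the symbol $\emptyset$, such that:
\begin{itemize}
\item[(a)] $\Pr(\Phi\ne\emptyset)\ge c_1$, where $c_1>0$ does not depend on the parameters;
\item[(b)] $\Phi$ takes at most $N=AK^2e^{CJ}$ values;
\item[(c)] the rows in the two ports of $\Phi$ satisfy $\cH(w|_{\Pi\cup\Pi'}\,|\,\Phi)\le C/A$;
\item[(d)] if $b_\phi=\Pr(\Phi=\phi\,|\,w|_{S_\phi})$ and $b_\emptyset=\Pr(\Phi=\emptyset)$, then the sum $b$ of all these functions satisfies $Eb^2\le1+16/K^2$.
\end{itemize}
\end{lem}
\begin{proof}
We describe the construction in $B_{2\ell}$. It is to be applied in a cell chosen uniformly and independently. Then $b$ is an average of $K^2$ independent variables of mean one, and (d) follows from Lemma \ref{lProj}.

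Let $\mathcal M$ be the maximum of $M(x+B_{C_2JR})$ over $x\in B_{2\ell}$, where $C_2$ is a large constant. Always $\mathcal M\le CJR$. Also, each of these boxes lies in one of at most $Ce^{2J}$ fixed boxes of radius $J^2R$. So Lemma \ref{lTail}, with $k=\lceil4t\rceil$, gives $P(\mathcal M>CV)\le Ce^{-t}$.

By Proposition \ref{pLog}, $EM_\ell\ge0.9U$. By Lemmas \ref{lTail} and \ref{lScale}, $EM_\ell^2\le CU^2$. By the Paley--Zygmund inequality, the event
\[
\{M_\ell\ge0.8U,\ \mathcal M\le CV\}
\]
therefore has probability at least some $c_1>0$. Off this event put $\Phi=\emptyset$.

On this event, let $\Gamma$ be the set of paths in $B_\ell$ between two sites $x_*,x^*$ for which $W(\Gamma)=e^{M_\ell}$. By \eqref{len} and \eqref{V}, $h(x^*-x_*)\ge cC_2JR$. Consider the bands $\{kR\le h<(k+1)R\}$ with $k\in4\Z$ that lie between these two heights. For a path in $\Gamma$, look at its last upward crossing of each of the lowest $2J$ bands, and at its first upward crossing of each of the highest $2J$ bands. The \emph{head} of the path runs up to the end of the former crossings, and the \emph{tail} runs from the start of the latter.

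Removing the head or the tail leaves a path in $B_\ell$. So \eqref{len} shows that at least half of $W(\Gamma)$ comes from paths whose head and tail have length at most $CJR$. If $C_2$ is large, the head of such a path ends before its tail begins. At each end, at least $J$ of the crossings have length at most $CR$.

Record $J$ such bands at each end, and record the endpoints of these crossings to precision $cR$, with $c$ small. There are at most $C(\ell/R)^4e^{CJ}\le e^{CJ}$ possible records. Let $\mathcal D$ be a record of largest weight, so that its paths have total weight at least $e^{M_\ell-CJ}$.

Along a crossing, $h$ increases by at least $R-c_0$. So for at least one sign $\s$, the function $u-\s h$ changes by at least $R-c_0$. For each recorded crossing we can therefore choose, as a function of $\mathcal D$, $\lfloor A/10\rfloor$ disjoint ports of a common sign. Each of them has the band in its middle third, up to a bounded error, and separates the two endpoints of the crossing.

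This gives $J\lfloor A/10\rfloor$ ports at each end, and all of them are disjoint. Pair the lower ports with the upper ones, and let $\Phi$ be a uniformly chosen pair. Then (b) is clear, and (c) follows from $H(\mathcal D)\le CJ$ and superadditivity.

It remains to check that $\Phi$ is rich. Cut the paths with record $\mathcal D$ at the endpoints $q_1,q_2$ and $q_3,q_4$ of the two crossings in question. The portions before $q_1$ and after $q_4$ contribute at most $e^{\mathcal M}$ each. The portion from $q_2$ to $q_3$ lies in $S_\Phi$. So for some choice of the four sites,
\[
g_D(q_1,q_2)\,g_{S_\Phi}(q_2,q_3)\,g_{D'}(q_3,q_4)\ge e^{M_\ell-CV},
\]
where $D$ and $D'$ are the parts of the two bands within distance $CR$ of $q_1$ and of $q_3$. Every path through $\Pi$ meets every path counted in $g_D(q_1,q_2)$, and similarly for $\Pi'$. Lemma \ref{lCross} gives
\[
g_\Pi(z,x)\,g_D(q_1,q_2)\le e^{\mathcal M}g_{S_\Phi}(z,q_2),\qquad
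g_{\Pi'}(z',x')\,g_{D'}(q_3,q_4)\le e^{\mathcal M}g_{S_\Phi}(q_3,x').
\]
Now \eqref{rich} follows from \eqref{Gb} and \eqref{V}.
\end{proof}

\subsection{Proof of Theorem \ref{tAlpha}}\label{ssIns}

We insert rich frames into a chain. Take $R^*=2^jR\in[C_3K\ell,2C_3K\ell)$, with $C_3$ a large constant. Then $n_0\le C(J+\log K)$.

\emph{Step 1: the construction.} Let $\pi$ be the law of $\Phi$. For a frame $\phi$, let $P_\phi$ be the law on $S_\phi$ with density $b_\phi/\pi(\phi)$. Under $P_\phi$ the frame is a.s.\ rich. Let $\psi_\phi$ be the density of the marginal of $P_\phi$ on the two ports.

Sample $\Phi_1,\dots,\Phi_m$ independently from $\pi$. Then build a chain, with vectors $\zeta_i$ that will be specified shortly.

Suppose that $\Phi_i=(\Pi,\Pi')$. In unit $i$, one of legs $1,2$ has a port with the sign of $\Pi$, and one of legs $3,4$ has a port with the sign of $\Pi'$. If legs $1,2,3$ have their nominal displacements, declare a \emph{success} with probability $\min(1,\psi_{\Phi_i})$, evaluated at the rows of these two ports. In every other case with $\Phi_i\ne\emptyset$, declare a \emph{failure}. After a success:
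\begin{itemize}
\item delete all rows from the bottom level of the first port to the top level of the second, except those in the two ports;
\item translate the second port, and everything above it, so that the ports have the same relative position as in $\Phi_i$;
\item fill the corresponding translate $\tau_i+S_{\Phi_i}$ according to $P_{\Phi_i}$, conditioned on the rows in the ports, and fill the rest of the gap with fresh rows.
\end{itemize}
Let $\tilde w$ be the resulting rows, and let $\tilde g$ be the corresponding total weights.

The vector $\tau_i$ is the new starting point of unit $i$ plus a function of $\Phi_i$. We use the same formula after a failure, and we let the function vanish at $\emptyset$. If $\Delta_i=0$ and there is no failure at $i$, then $\tau_{i+1}-\tau_i$ is a fixed vector, plus $\zeta_i$, plus a function of $(\Phi_i,\Phi_{i+1})$ of size at most $CK\ell$. We choose $\zeta_i$ to cancel this function, and we put $\zeta_m=0$. In all cases the sets $\tau_i+\mathcal B$ are disjoint, by Lemma \ref{lChain}(c).

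By Lemma \ref{lChain}(b), Lemma \ref{lFrame}(c) and Pinsker's inequality, each failure has probability at most $\e_1:=C(\sqrt\e+A^{-1/2})$. So each success has probability at least $c_1/2$.

\emph{Step 2: the weight.} Consider the paths counted in $Z$, before the insertions. They meet the band of a port only inside that port. In each successful unit, cut at the endpoints $z,x$ of the first crossing of the first port, and at the endpoints $z',x'$ of the last crossing of the second port. Fixing these four sites costs a factor of at most $R^C$.

The portion from $x$ to $z'$ has weight at most $2e^{M^{(i)}}$, where $M^{(i)}=M(X_{i-1}+B_{CR})$. The portions between successful units use only rows that are kept. By \eqref{rich} and \eqref{Gb}, for the initial site $z_0$ and the translated final site $\tilde X$,
\[
\log\tilde g(z_0,\tilde X)\ge\log Z+\sum_{i\text{ successful}}\big(U/2-C\log R-M^{(i)}\big).
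\]

The boxes $X_{i-1}+B_{CR}$ are disjoint, and $\e n_0\le y$. So Lemma \ref{lChain}(b), superadditivity, \eqref{DV} and Lemma \ref{lTail} give $\sum_iEM^{(i)}\le Cm\,U(Ce^yR)$. Also $M^{(i)}\le CR$. Hence $\sum_iEM^{(i)}\le CmV$. By Lemma \ref{lChain}(a) and \eqref{V},
\begin{equation}\label{gain}
E\log\tilde g(z_0,\tilde X)\ge\tfrac18c_1mU-CR,\qquad E\,h(\tilde X-z_0)^+\le CmK\ell.
\end{equation}

\emph{Step 3: the entropy.} Write $\boldsymbol\Phi=(\Phi_i)$. Let $F$ be the set of failures, and let $Y=(F,\tau_1,\dots,\tau_m)$. The increment $\tau_{i+1}-\tau_i$ is determined by $\Delta_i$, together with $\Phi_i$ if $i\in F$. Therefore
\[
H(Y)\le\log N+m\big(\e n_0+C\sqrt{\e_1}\log(2N)\big).
\]

Let $P_{\boldsymbol\Phi,Y}$ be the law which equals $P_{\Phi_i}$ on $\tau_i+S_{\Phi_i}$ for each successful $i$, and $P$ elsewhere, independently. Condition on $(\boldsymbol\Phi,\mathbf p)$, and keep the deleted rows as extra coordinates, with reference law $P$. Let $f$ be the density of the rows of the chain.

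A success multiplies the density by $\min(1,\psi_\phi)\,b_\phi/(\pi(\phi)\psi_\phi)$, which is at most $b_\phi/\pi(\phi)$. So, given also $F$, the density with respect to $P_{\boldsymbol\Phi,Y}$ is at most $f$ divided by the conditional probability of $F$. It follows that, given $(\boldsymbol\Phi,Y)$, the mean relative entropy of $\tilde w$ with respect to $P_{\boldsymbol\Phi,Y}$ is at most $\e n_0m+H(Y)$.

Given $Y$, the mean relative entropy of $\boldsymbol\Phi$ with respect to $\pi^{\otimes m}$ is at most $H(Y)$. Let $P_Y$ be the average of $P_{\boldsymbol\Phi,Y}$ under $\pi^{\otimes m}$. By the chain rule, given $Y$, the mean relative entropy of $\tilde w$ with respect to $P_Y$ is at most $\e n_0m+2H(Y)$.

The density $dP_Y/dP$ is a product of copies of $b$, over the disjoint sets $\tau_i+\mathcal B$ with $i\notin F$. So Lemma \ref{lFrame}(d) and \eqref{tri} give
\[
\cH(\tilde w)\le2\e n_0m+4H(Y)+16m/K^2.
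\]
Recall that $n_0+\log N\le C(ty+\log K+\log A)$. So we can take $A$ large and then $\e$ small, depending only on $K$ and $t$, so that
\begin{equation}\label{cost}
\cH(\tilde w)\le Cmy/K^2+4\log N.
\end{equation}

\emph{Step 4: the contradiction.} Apply Proposition \ref{pUp} to $\tilde w$ with $L=K^3\ell$, and let $m\to\infty$. By \eqref{gain}, \eqref{cost} and Lemma \ref{lScale},
\[
\tfrac18c_1U\le CK^{-2}\,U(CK^3e^y\ell)\le CK^{-1/5}\,U.
\]
Neither $c_1$ nor $C$ depends on $K$, so this is false for large $K$. Theorem \ref{tAlpha} is proved.\qed

\subsection{Return to the rate function}

\begin{proof}[Proof of Theorem \ref{tMain}]
Let $\lambda>\lambda_*$. By \eqref{lstar} there is an $\eta_*$ such that the rows
\[
w(x,e)=\omega(x,e)e^{\eta_*\cdot e-\lambda}
\]
satisfy the hypotheses of Section \ref{sKill}. By \eqref{alpha}, Lemma \ref{lConc} and the Borel--Cantelli lemma, almost surely
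\begin{equation}\label{shape}
\max_{z,x\in B_n}\big|\log G(z,x)+\alpha(x-z)\big|=o(n).
\end{equation}
Compare the regions of convergence of the two sides of
\[
\sum_xG(0,x)e^{(\eta-\eta_*)\cdot x}=\sum_ne^{-\lambda n}E_\omega e^{\eta\cdot X_n}.
\]
This shows that $x\mapsto\alpha(x)+\eta_*\cdot x$ is the support function of the convex body $\{\Lambda\le\lambda\}$. If $v,v'$ are outward normals at the same boundary point, then $\alpha(v+v')=\alpha(v)+\alpha(v')$. By Theorem \ref{tAlpha} they lie on one ray. This proves part 1.

Now let $I$ be affine on a segment as in part 2. Let $\eta$ be a subgradient of $I$ at its midpoint. Then the whole segment lies in $\partial\Lambda(\eta)$. If $\Lambda(\eta)=\lambda_*$, then also $0\in\partial\Lambda(\eta)$. Since $I$ is affine on the convex set $\partial\Lambda(\eta)$, the segment could then not meet $\mathcal A$. Thus $\Lambda(\eta)>\lambda_*$. The points of the segment are then outward normals to the level set at $\eta$, and part 1 applies.
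\end{proof}

\begin{proof}[Proof of Theorem \ref{tPath}]
Take $\eta\in\partial I(v)$ and $\lambda=\Lambda(\eta)$. As above, $\lambda>\lambda_*$ and $I(v)=\alpha(v)+\eta_*\cdot v-\lambda$. The probability of visiting $z$ by time $n$ and having $X_n=x$ is at most
\[
e^{\lambda n-\eta_*\cdot x}\,G(0,z)\,G(z,x).
\]
By Theorem \ref{tAlpha} and compactness, there is a $c_\e>0$ such that $\alpha(z)+\alpha(nv-z)\ge n\alpha(v)+c_\e n$ whenever $|z|\le n$ and $\operatorname{dist}(z,[0,nv])>\e n$. By \eqref{shape}, the two events in the theorem occur together with probability at most $\exp\{-n(I(v)+c_\e-C\delta)+o(n)\}$. By Theorem \ref{tV}, the conditioning event has probability at least $e^{-nI(v)-o(n)}$. It remains to take $\delta<c_\e/C$.
\end{proof}

\section{Concluding Remarks and Open Problems}\label{sOpen}

\begin{enumerate}
\item A radial affine piece in $\mathcal A$ would correspond to two optimal strategies with the same direction and different speeds. Such paths need not cross, and our argument says nothing about them.
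\begin{op}
Is $I$ strictly convex along rays in $\mathcal A$?
\end{op}
By Theorem \ref{tMain}, a positive answer would show that $I$ is not affine on any segment in $\mathcal A$.

\item Uniform killing was used throughout, by way of \eqref{len}. It is not available at the level $\lambda_*$, which describes $I$ on the region where $I$ is affine along segments to the origin.
\begin{op}
When the set $\{\Lambda=\lambda_*\}$ has non-empty interior, is its boundary a $C^1$ curve?
\end{op}

\item Lemma \ref{lStraight} and the estimates of Section \ref{sUpper} make no essential use of the dimension. An extension to $d\ge3$ would need a substitute for the forced crossings behind \eqref{turn} and \eqref{rich}.
\end{enumerate}

\appendix
\section{Entropy and Prescribed Marginals}

We write $H(Y)$ for the Shannon entropy of a discrete variable $Y$. For random rows $w$ on a set of sites, $\cH(w)$ is the relative entropy of their law with respect to $P$. The quantity $\cH(w\,|\,Y)$ is the mean relative entropy of their conditional law given $Y$, and here the set of sites may depend on $Y$. We use the following standard facts.

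Conditioning on more can only increase $\cH$. Since $P$ is a product measure, $\cH$ is superadditive over disjoint sets of sites. Also,
\begin{equation}\label{MI}
H(Y)-H(Y\,|\,w)=\cH(w\,|\,Y)-\cH(w).
\end{equation}
In particular $\cH(w\,|\,Y)\le H(Y)$ if $w$ has law $P$. For any function $\varphi$ of the rows,
\begin{equation}\label{DV}
E\varphi(w)\le\cH(w)+\log\int e^\varphi\,dP.
\end{equation}
Finally, suppose that the law of $w$ has relative entropy $\cH'$ with respect to some $P'\ll P$. Applying the analogue of \eqref{DV} for $P'$ to $\varphi=\log(dP'/dP)$ gives
\begin{equation}\label{tri}
\cH(w)\le2\cH'+\log\int(dP'/dP)^2\,dP.
\end{equation}

\begin{lem}\label{lMarg}
Let $P_1,P_2$ be probability measures on standard Borel spaces, and let $0<\e'<1/4$. Let $\nu$ be a measure on the product whose density $\varphi$ satisfies $\int(1-\varphi)^+\,dP_1\,dP_2\le\e'^2/10$. Then there are sets $\cG_i^0$ with $P_i(\cG_i^0)\ge1-\e'/10$ for which the following holds. Whenever $\cG_i\subset\cG_i^0$ and $P_i(\cG_i)\ge1-\e'$, some measure $\nu'\le\nu$ has marginals $(1-4\e')P_i(\cdot\,|\,\cG_i)$, $i=1,2$.
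\end{lem}
\begin{proof}
Let $\cG_i^0$ be the set where the integral of $(1-\varphi)^+$ over the other variable is at most $\e'$. The bound on its probability is Markov's inequality.

For measurable $D_i\subset\cG_i$, put $a_i=P_i(D_i\,|\,\cG_i)$. By a theorem of Kellerer \cite{Ke} (see also \cite{St}), the measure $\nu'$ exists provided that
\[
\nu(D_1\times D_2)\ge(1-4\e')(a_1+a_2-1)
\]
for all such sets. We may assume that $a_1+a_2>1$, so that $\min(a_1,a_2)\le2a_1a_2$. Then
\[
\nu(D_1\times D_2)\ge(1-2\e')a_1a_2-\e'\min(a_1,a_2)\ge(1-4\e')a_1a_2,
\]
and $a_1a_2\ge a_1+a_2-1$.
\end{proof}

\begin{lem}\label{lProj}
Let $w$ have law $P$ on a finite set $B$, and let $\Phi$ be a random variable with finitely many values. For each value $\phi$, let $S_\phi$ be a possibly empty set of the form $B\cap\{a\le h<a'\}$. Then $b=\sum_\phi\Pr(\Phi=\phi\,|\,w|_{S_\phi})$ satisfies $Eb=1$ and $Eb^2\le16$.
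\end{lem}
\begin{proof}
The first claim is clear. For a function $\xi\ge0$ of $w$,
\[
E[\xi b]\le E\max_{a,a'}E\big[\xi\,\big|\,w|_{\{a\le h<a'\}}\big].
\]
By independence, this conditional expectation is obtained by conditioning first on the rows with $h\ge a$, and then on the rows with $h<a'$. As in Cairoli's inequality \cite{Ca}, two applications of Doob's inequality bound the right side by $4\|\xi\|_2$. Take $\xi=b$.
\end{proof}

\end{document}
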